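\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lema}{Lemma}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title[Flux insertions and free group factors]{An estimate for flux insertions and applications to free group factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain an estimate for products of flux insertions, which are elementary transformations of unitary connections on the Cayley graph of a small cancellation group. It allows us to remove the relators of suitable presentations without changing the group von Neumann algebra. As a consequence, we determine when the factor of a few-relator random group is a free group factor. Let $\Gamma$ have $n\geq2$ generators and $m\geq1$ random relators of length $L$. With probability tending to one as $L\to\infty$, $\mc L(\Gamma)$ is isomorphic to $\mc L(\mb F_2)$ if and only if $m\leq n-2$. In particular, a generic one-relator group on at least three generators, and each of its subgroups of finite index, has the same von Neumann algebra as a free group.
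\end{abstract}
\maketitle

\section{Introduction}

Free entropy was used by D. Voiculescu (\cite{Vo}) to rule out Cartan subalgebras in the free group factors, and by L. Ge (\cite{Ge}) to rule out tensor decompositions. M. Stefan (\cite{St}) showed that even their subfactors of finite index contain no regular non-prime subfactor and no regular diffuse hyperfinite subalgebra. Behind these results lies a recognition problem: which of the factors that share such properties actually are free group factors? Entropy estimates give negative answers. The strongly $1$-bounded algebras of K. Jung (\cite{Ju}) are never free group factors, and D. Shlyakhtenko (\cite{Sh2}) proved that they include $\mc L(\Gamma)$ whenever $\Gamma$ is finitely presented and sofic with $\beta_1^{(2)}(\Gamma)=0$.

For a long time the positive answers for groups came from splittings over finite subgroups, through the work of K. Dykema (\cite{Dy}) and F. R\u adulescu (\cite{Ra}). Two advances were made in 2026. D. Shlyakhtenko (\cite{Sh3}) showed that surface groups and other Fuchsian groups give free group factors, as P. de la Harpe and D. Voiculescu had asked. OpenAI (\cite{OA}) proved that the free group factors are all isomorphic. The question of what happens for a typical presentation was left open.

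In the few-relator model one fixes $n$ and $m$, chooses $m$ cyclically reduced words of length $L$ in $n$ generators, uniformly and independently, and lets $L\to\infty$. The resulting groups are torsion-free and hyperbolic. They are freely indecomposable and not free (\cite{AO}), and already for $m=1$ they fall into exponentially many isomorphism classes (\cite{KSS}). Their $\ell^2$-Betti numbers are studied in \cite{KKW} and \cite{DS}.

We prove (Theorem \ref{t2}) that, with probability tending to one, such a group satisfies
$$\mc L(\Gamma)\simeq\mc L(\mb F_2)\quad\Longleftrightarrow\quad m\leq n-2 .$$
The new implication is from right to left. It follows from a deterministic criterion (Theorem \ref{t1}) involving only the overlaps between relators. The criterion also applies to the subfactors $\mc L(\Lambda)\subset\mc L(\Gamma)$ given by subgroups of finite index. We do not settle whether every subfactor of finite index in $\mc L(\mb F_2)$ is a free group factor.

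The proof replaces each relation $r_i=1$ by $r_i=\rho_i$ and moves the unitary $\rho_i$, called the flux, from $1$ to a Haar unitary. At the end the relation imposes nothing. The flux through a single face of the Cayley complex can be changed exactly, by sending a current to infinity along a tree (Lemmas \ref{l1} and \ref{l4}). The difficulty is to do this at all faces at once, equivariantly and invertibly. We move the flux by a drift and compensate the drift by random full turns, which do not affect the flux. The driving process is then a martingale in both directions of time, and one estimate (Lemma \ref{l2}) controls both the limiting map and its inverse. In the terms of \cite{CJ} and \cite{Po}, this untwists a Connes--Jones cocycle. It gives an isomorphism after adding free generators, which are then absorbed.

Several ideas are borrowed. The absorption step follows the scheme of \cite{OA}: a small cocycle with a prescribed value on a long word, a Nielsen move, and an iteration. Free stochastic equations attached to cocycles appear in \cite{Sh1}. Freely independent holonomies around faces are familiar from planar master fields (\cite{CDG}), and the Cohen--Lyndon property entered the subject through the wreath-like products of \cite{CIOS}. Lemma \ref{l1} uses a classical Nielsen reduction going back to \cite{FR}.

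\section{Notations}

Every von Neumann algebra carries a normal faithful tracial state $\tau$, which isomorphisms preserve and which is used to form free products. The canonical unitaries of $\mc L(\Gamma)$, or of a crossed product, are written $u_g$. If a group $\Lambda$ acts freely on a set $S$ with $d\leq\infty$ orbits, then the crossed product of $*_{f\in S}D$ by the shift is $\mc L(\Lambda)*D^{*d}$. We shall use the following results.

\smallskip\noindent
(F1) Each unitary of a $\mathrm{II}_1$-factor is a finite product of symmetries $1-2q$, where $q$ is a projection (\cite{Br}).

\noindent
(F2) The factors $\mc L(\mb F_k)$, $2\leq k\leq\infty$, are isomorphic (\cite{OA}). This serves only to replace an explicit rank by $2$.

\noindent
(F3) If $\Gamma$ is infinite, finitely presented and sofic, and $\beta_1^{(2)}(\Gamma)=0$, then $\mc L(\Gamma)$ is strongly $1$-bounded (\cite{Sh2}, \cite[Theorem 1.1]{HJK}). It is therefore not a free group factor (\cite{Ju}).

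\subsection{Relators}

Let $\Gamma=\langle s_1,\ldots,s_n\mid r_1,\ldots,r_m\rangle$, where $m\geq1$ and the $r_i$ are cyclically reduced of length $L$. A \emph{position} consists of one of the $2m$ words $r_j^{\pm1}$ and one of its $L$ letters. From each position one reads a periodic infinite word. Let $M_k(i)$ count the pairs, formed by a position in $r_i$ and any other position, from which the same first $k$ letters are read. Let $P\geq1$ be the least integer such that $M_{P+1}(i)=0$ for all $i$. Thus $P$ bounds the lengths of pieces. Put
\begin{equation}\label{Q}
Q=\max_i\Big(M_1(i)+2\sum_{k\geq2}M_k(i)\Big).
\end{equation}
We assume throughout that $L\geq30P$. The presentation then satisfies $C'(1/6)$ and no relator is a proper power.

Let $\mc G$ be the Cayley graph, with base vertex $o=1$. A \emph{face} $f=(\gamma,i)$ has base vertex $\gamma$, and its boundary $\partial f$ is the loop that reads $r_i$ from $\gamma$. The lifts of these boundaries to the Cayley tree $\mc T$ of $\mb F_n$ are oriented infinite geodesics, called \emph{lines}. Distinct lines share at most $P$ edges. Write $|I|$ for the number of edges of $I$. Since $d^2=d+2\sum_{k=2}^d(d-k+1)$, every segment $I$ of a line $A$ with $|I|\leq L$ satisfies
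\begin{equation}\label{overlap}
\sum_{B\neq A}|B\cap I|^2\leq Q,
\end{equation}
where $B$ runs over lines. Small cancellation theory gives three facts.

\smallskip\noindent
(S1) A geodesic of $\mc T$ between distinct vertices with the same image in $\mc G$ contains at least $L-3P$ consecutive edges of a line (\cite[Theorem V.4.4]{LS}). In particular, each $\partial f$ is an embedded cycle.

\noindent
(S2) There are paths $t_f$ from $o$ to the base vertices of the faces such that the loops $t_f\,\partial f\,t_f^{-1}$ form a free basis of $\pi_1(\mc G,o)=\ker(\mb F_n\to\Gamma)$. This is the Cohen--Lyndon property (\cite{CL}, see also \cite{Ar}).

\noindent
(S3) The group $\Gamma$ is infinite, torsion-free, hyperbolic and virtually cocompact special (\cite{LS}, \cite{Wi}, \cite{Ag}). Hence it is residually finite, and the kernel of any matrix over $\mb Z\Gamma$, acting on copies of $\ell^2(\Gamma)$, has integer von Neumann dimension (\cite{Sc}).

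\smallskip
We orient the edges of our graphs invariantly, and write $e_-$, $e_+$ for the ends of $e$. A \emph{cochain} $z$ is a function on edges which changes sign under reversal. Its sum along a path $p$ is $z(p)$. We put $dz(f)=z(\partial f)$ and call $z$ \emph{closed} if $dz=0$. For a closed $\ell^2$-cochain $z$ on $\mc G$ and any path $p_g$ from $o$ to $g$, set
\begin{equation}\label{cocycle}
b(g)(\gamma)=z(\gamma^{-1}p_g).
\end{equation}
Then $b(gg')=b(g)+u_gb(g')$. This identifies the closed $\ell^2$-cochains with the right $\mc L(\Gamma)$-module $\mc Z$ of cocycles $\Gamma\to\ell^2(\Gamma)$. One has $\dim\mc Z=1+\beta_1^{(2)}(\Gamma)\geq n-m$.

\subsection{Connections}

Let $D=\mc L(\mb F_3)$, with free generators $c_1,c_2,c_3$. We work in two settings. Each has a graph $Y$, a set $S$ of \emph{sources}, and for $f\in S$ a vertex $v_f$ and a path $p_f$ from $o$ to $v_f$.

\smallskip\noindent
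(I) The sources are the faces. The graph $Y$ is obtained from $\mc G$ by adding, for each face $f$, a new vertex $v_f$ and an edge, the \emph{stalk}, from $v_f$ to the base vertex of $f$. The loop $\omega_f$ at $v_f$ follows the stalk, goes around $\partial f$ and returns. The path $p_f$ is $t_f$ followed by the reversed stalk. The acting group is $\Gamma$.

\noindent
(II) The set $S$ is a subgroup $\Lambda\subset\Gamma$. Here $Y=\mc G$, $v_f=f$, and $p_f$ is a geodesic. The acting group is $\Lambda$.

\smallskip
Let $\mc N=*_{f\in S}D_f$ be a free product of copies of $D$, with the shift action $\sigma$. A \emph{connection} assigns a unitary $x_e\in\mc N$ to each edge, the reversed edge receiving $x_e^*$. The ordered product along a path $p$ is $x_p$. In (I) we require that the \emph{flux} $\rho_f=x_{\omega_f}$ belong to $D_f$. In (II) we require that $x_p=1$ for every loop $p$, and put $\rho_f=1$.

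In both settings, by (S2) for (I), the product along any loop at $o$ is a word in the unitaries $x_{p_f}\rho_fx_{p_f}^*$. Therefore the algebra
$$\mc N(x)=\bigvee_{f\in S}x_{p_f}D_fx_{p_f}^*$$
contains $x_pD_fx_p^*$ for every path $p$ from $o$ to $v_f$. We call $x$ \emph{free} if the algebras $x_{p_f}D_fx_{p_f}^*$ are freely independent and $\mc N(x)=\mc N$. We call it \emph{equivariant} if $\sigma_g(x_e)=x_{ge}$. The trivial connection $x_e=1$ has both properties.

A \emph{system of currents} is an equivariant family of real cochains $h_f$, $f\in S$, with paths $\pi_{f,e}$ from $v_f$ to $e_-$ for the edges in the support of $h_f$, such that
\begin{equation}\label{kappa}
\kappa=\sup_e\sum_{f\in S}h_f(e)^2(1+|\pi_{f,e}|)^2<\infty .
\end{equation}
In (II) we require that $h_f$ be closed. In (I) we require that $v_f$, the support of $h_f$ and the paths $\pi_{f,e}$ lie in a tree $T_f\subset Y$, and that the following hold.

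\smallskip\noindent
(C1) The loop $\omega_f$ consists of a path $p\subset T_f$ with $h_f(p)=1$, followed by edges on which $h_f$ vanishes.

\noindent
(C2) For $f'\neq f$, the loop $\omega_{f'}$ is a concatenation of paths $p\subset T_f$ with $h_f(p)=0$ and of edges on which $h_f$ vanishes.

\smallskip
Let $\Delta$ be self-adjoint and affiliated with $D_f$. The \emph{insertion} of $\Delta$ at $f$ leaves the edges outside the support of $h_f$ unchanged, and on the support it is given by
\begin{equation}\label{ins}
x'_e=x_\pi^*\,e^{ih_f(e)\Delta}\,x_\pi x_e,\qquad\pi=\pi_{f,e}.
\end{equation}
Let $p$ be a path, and let $\pi$ go from $v_f$ to its origin. In setting (I) assume that both lie in $T_f$. Induction on $|p|$ gives
\begin{equation}\label{inspath}
x'_p=x_\pi^*\,e^{ih_f(p)\Delta}\,x_\pi x_p .
\end{equation}
It follows that $x'$ is a connection. In (I), its flux at $f$ is $e^{i\Delta}\rho_f$ by (C1), and the other fluxes are unchanged by (C2). It also follows that $x_\pi^*\Delta x_\pi$ is unchanged, so that the insertion of $-\Delta$ undoes that of $\Delta$. Formula (\ref{ins}) gives $\mc N(x')\subset\mc N(x)$, and hence $\mc N(x')=\mc N(x)$.

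A \emph{gauge transformation} by unitaries $(g_v)$ replaces $x_e$ by $g_{e_-}x_eg_{e_+}^*$ and $D_f$ by $g_{v_f}D_fg_{v_f}^*$. It commutes with insertions and preserves the distances $\|x_e-x'_e\|_2$. Choose paths $p_v$ from $o$ to each vertex, with $p_o$ trivial and $p_{v_f}=p_f$, and take $g_v=x_{p_v}$. In this \emph{standard gauge}, $x_{p_f}=1$ and each $x_e$ is a word in the fluxes. If $x$ is free, the transformed algebras $D_f$ are again freely independent and generate $\mc N$.

\section{Estimate for flux insertions}

Fix a system of currents in either setting. Lemma \ref{l1} says that a single insertion is exact. Lemma \ref{l2} shows that a product of many small insertions hardly depends on their order, and Lemma \ref{l3} passes to the limit.

\begin{lema}\label{l1}
An insertion takes free connections to free connections.
\end{lema}

\begin{proof}
Put $x$ in the standard gauge. Let $G$ be the abstract free product of the unitary groups $G_f=\mc U(D_f)$. The words that express the $x_e$ in terms of the fluxes define a $G$-valued connection $\xi$ which lifts $x$. Formula (\ref{ins}) makes sense in $G$ and gives a lift $\xi'$ of $x'$. The argument that gave $\mc N(x')=\mc N(x)$ now shows that the subgroups $w_fG_fw_f^{-1}$, with $w_f=\xi'_{p_f}$, generate $G$. We claim that this forces the algebras $w_fD_fw_f^*$ to be freely independent.

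It suffices to consider finitely many of them. Their conjugating words involve finitely many factors, and we may apply the retraction of $G$ that kills all the others. Thus we may assume that $S$ is finite. Consider the moves which replace one $w_f$ by $gw_f$, with $g\in w_{f'}G_{f'}w_{f'}^{-1}$ for some $f'$. They are reversible, and they preserve both the generated subgroup and free independence. Using them, minimize the sum of the syllable lengths of the $w_f$. Then $w_f$ does not end with a letter of $G_f$. For $f'\neq f$, it does not begin with $w_{f'}$ followed by a letter of $G_{f'}$.

Consequently, for $f\neq f'$, the normal form of $w_f^{-1}w_{f'}$ neither begins in $G_f$ nor ends in $G_{f'}$. In a product of elements $w_{f_j}g_jw_{f_j}^{-1}$ with $f_j\neq f_{j+1}$ and $g_j\neq1$, all the letters $g_j$ therefore survive, and so does the initial $w_{f_1}$. Such a product has length one only if it has one term and $w_{f_1}=1$. Since every element of every $G_f$ is obtained, all the $w_f$ are trivial. This proves the claim.
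\end{proof}

Let $D^0\subset D$ be generated by two of $c_1,c_2,c_3$, and let $c$ be the third. Fix a nonzero projection $q\in D^0$ and put $B=\mb Cq+\mb C(1-q)$. The algebra $q(B\vee\{c\}'')q$ is diffuse. It therefore contains an abelian subalgebra $\mc A$ which, with its normalized trace $\mb E$, is the algebra of a Poisson process $(\nu_t)_{0\leq t\leq1}$ of intensity $\frac12$. Define
\begin{equation}\label{Z}
Z_t=\pi tq-2\pi\nu_t .
\end{equation}
The increments $Z_J$ over disjoint intervals $J$ are independent, with $\mb EZ_J=0$ and $\mb EZ_J^2=2\pi^2|J|$. On the other hand, $e^{iZ_t}=e^{i\pi tq}$ is not random, and $e^{iZ_1}=1-2q$. The copies of these objects in $D_f$ are marked with the index $f$.

Let $W\subset S$ be a finite ordered set and let $k\geq1$. Divide $[0,1]$ into $2^k$ equal intervals. For each interval $J$ in turn, and for each $f\in W$ in order, insert $Z_J^f$ at $f$. Call the resulting transformation $\Phi_{W,k}$, and call its inverse $\Psi_{W,k}$.

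\begin{lema}\label{l2}
For every edge $e$ and every $\epsilon>0$ there are a finite set $W_0\subset S$ and an integer $k_0$ such that
$$\|\Phi_{W,k}(x)_e-\Phi_{W',k'}(x)_e\|_2<\epsilon$$
for all finite ordered sets $W,W'\supset W_0$, all $k,k'\geq k_0$, and all free connections $x$ with $\rho_f\in D_f^0$ for every $f$. The same holds for $\Psi$.
\end{lema}

\begin{proof}
The transformation $\Psi$ has the same form as $\Phi$, with the order of $W$ and the direction of time reversed and with $-h_f$ in place of $h_f$. So we only treat $\Phi$. Pass to the standard gauge, in which $x$ takes values in $\bigvee_fD^0_f$. The constants $C$ below depend only on $\kappa$.

At any stage, let $\mc P$ be the algebra generated by all the $D_f^0$ and by the parts of the processes $Z^f$ used so far. The current connection takes values in $\mc P$. Let $g\in L^2(\mc A_f)$ be a function of the unused increments of $Z^f$. Then, for $a,b\in\mc P$,
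\begin{equation}\label{mart}
\begin{gathered}
E_{\mc P}(agb)=\mb E(g)\,aq_fb,\\
\|a(g-\mb E(g)q_f)b\|_2\leq\Var(g)^{1/2}\min\{\|a\|\,\|b\|_2,\ \|a\|_2\|b\|\}.
\end{gathered}
\end{equation}
Indeed, $\mc P$ and $\mc A_f\oplus\mb C(1-q_f)$ are free with amalgamation over the algebra $B'$ generated by $B_f$ and the used part of $Z^f$. The element $g^\circ=g-\mb E(g)q_f$ has expectation zero on $B'$. Hence $E_{\mc P}(g^{\circ*}yg^\circ)=\Var(g)q_fE_{B'}(y)$ for $y\in\mc P$, which gives (\ref{mart}). A sum of terms $agb$ over successive stages thus splits into a \emph{drift}, estimated by the triangle inequality, and a sum of mutually orthogonal \emph{centered} terms.

For a connection $y$ and $\pi=\pi_{f,e}$, write $R_{f,e}(y)[g]=y_\pi^*gy_\pi y_e$. If $y$ and $y'$ take values in $\mc P$, then the drift and the centered part of $R_{f,e}(y)[g]-R_{f,e}(y')[g]$ have norms at most $|\mb Eg|\,d$ and $\Var(g)^{1/2}d$, where
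\begin{equation}\label{lip}
d=2\sum_{e'\in\pi e}\|y_{e'}-y'_{e'}\|_2 .
\end{equation}
For $R_{f,e}(y)[g]$ alone the same bounds hold with $d=1$.

Inserting $Z_J^f$ adds $R_{f,e}(y)[g^f_J(h_f(e))]$ to $y_e$, where $g_J(h)=e^{ihZ_J}-1$. For all real $h$,
\begin{equation}\label{gJ}
|\mb Eg_J(h)|\leq\pi^2h^2|J|,\qquad\Var g_J(h)\leq2\pi^2h^2|J| .
\end{equation}
We compare $g_J(h)$ with
$$\xi_J(h)=(e^{-2\pi ih}-1)\nu_J+i\pi h|J|q,$$
which is additive in $J$ and also satisfies (\ref{gJ}). For $h^2\leq\kappa$,
\begin{equation}\label{gxi}
|\mb E(g_J(h)-\xi_J(h))|+\Var(g_J(h)-\xi_J(h))\leq Ch^2|J|^2 .
\end{equation}
The bound on the mean follows from $\mb Eg_J=\exp(\mb E\xi_J)-1$. For the variance, note that $|g_J-\xi_J|\leq C|h||J|$ where $\nu_J\leq1$, and $|g_J-\xi_J|\leq C|h|\nu_J$ elsewhere, while $\mb E(\nu_J^2;\,\nu_J\geq2)\leq C|J|^2$.

Assume $k\leq k'$ and put $\delta=2^{-k}$. For $t$ a multiple of $\delta$, let $x(t)$ and $x'(t)$ be the connections reached in the two procedures once all the intervals up to time $t$ have been used. Let $\mc P_t$ be generated by the $D^0_f$ and the $Z^f_s$, $s\leq t$, and let $I=(t,t+\delta]$.

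Consider the second procedure during $I$. By (\ref{kappa}), (\ref{mart}) and (\ref{gJ}), every intermediate connection $y$ satisfies $\|y_e-x'_e(t)\|_2\leq C\sqrt\delta$ for all $e$. Now $x'_e(t+\delta)-x'_e(t)$ is a sum of terms $R_{f,e}(y)[g_J^f]$. In each term replace $g_J^f$ by $\xi^f_J$, and then $y$ by $x'(t)$. By (\ref{gxi}), the first replacement produces a total drift and a total squared centered norm that are both at most $C\delta^2$. In the second replacement, (\ref{lip}) gives $d\leq C(1+|\pi_{f,e}|)\sqrt\delta$. By (\ref{kappa}) it produces a drift of at most $C\delta^{3/2}$ and a squared centered norm of at most $C\delta^2$. Since $\xi_J$ is additive,
\begin{equation}\label{euler}
\begin{gathered}
x'_e(t+\delta)=x'_e(t)+\sum_{f\in W'}R_{f,e}(x'(t))\big[\xi^f_I(h_f(e))\big]+\varrho_e(t),\\
\|\varrho_e(t)\|_2\leq C\delta,\qquad\|E_{\mc P_t}\varrho_e(t)\|_2\leq C\delta^{3/2}.
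\end{gathered}
\end{equation}
The same holds for $x(t)$, with $W$ in place of $W'$.

Subtract the two equations and sum over time. The remainders contribute at most $C\delta$ to the squared norm. Put
$$U_e(t)=\|x_e(t)-x'_e(t)\|_2^2,\qquad\eta_e=\delta+\sum_{f\notin W_0}h_f(e)^2 .$$
Use (\ref{lip}) and the Cauchy--Schwarz inequality for $f\in W\cap W'$, and the bounds with $d=1$ for the other sources. This gives, entrywise,
$$U(t)\leq C\eta+C\delta\sum_{s<t}\mathsf K\,U(s),$$
where
$$\mathsf K(e,e')=\sum_fh_f(e)^2(1+|\pi_{f,e}|)\,\#\{\text{occurrences of $e'$ in }\pi_{f,e}e\}.$$
The matrix $\mathsf K$ is nonnegative and its row sums are at most $\kappa$. Iteration yields $U(1)\leq Ce^{C\mathsf K}\eta$. As $k\to\infty$ and $W_0$ exhausts $S$, the vector $\eta$ stays bounded and tends to zero at each edge. By dominated convergence, so does $e^{C\mathsf K}\eta$.
\end{proof}

\begin{lema}\label{l3}
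Let $x$ be a free equivariant connection with $\rho_f\in D^0_f$. Then $\Phi_{W,k}(x)$ converges on each edge to a free equivariant connection $x'$.
\newline i) In setting (I), the fluxes of $x'$ are $(1-2q_f)\rho_f$.
\newline ii) In setting (II), let $x$ be trivial and let $b$ be the cocycle associated with $h_1$ by (\ref{cocycle}). For $g\in\Lambda$, $j\in\{0,1\}$ and $\eta=\|b(g)-j\delta_1\|_2$, one has
$$\|(1-2q_1)^jx'_{p_g}-1\|_2\leq10(\eta+\eta^2).$$
\end{lema}

\begin{proof}
By Lemma \ref{l2} the limit exists and does not depend on the orders chosen. Since $\sigma_g(\Phi_{W,k}(x)_e)=\Phi_{gW,k}(x)_{ge}$, it is equivariant. In (I), the flux of $\Phi_{W,k}(x)$ at $f\in W$ is $e^{iZ_1^f}\rho_f$, which proves i). Free independence passes to the limit by Lemma \ref{l1}.

To see that $\mc N(x')=\mc N$, choose finite ordered sets $W_k$ exhausting $S$. Write $\Psi_k=\Psi_{W_k,k}$ and $x^{(k)}=\Phi_{W_k,k}(x)$. Each $x^{(k)}$ is free and its fluxes lie in the algebras $D_f^0$. Lemma \ref{l2} therefore applies to it. As $\Psi_k(x^{(k)})=x$, we get
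$$\lim_{l\to\infty}\ \sup_{k\geq l}\|\Psi_l(x^{(k)})_e-x_e\|_2=0 .$$
For fixed $l$, $\Psi_l(y)_e$ is a finite word in the $y_{e'}$ and in fixed unitaries, so it is continuous in $y$. Letting $k\to\infty$ shows that $\Psi_l(x')\to x$ on each edge. Since $\mc N(\Psi_l(x'))=\mc N(x')$, it follows that $\mc N=\mc N(x)\subset\mc N(x')$.

For ii), let $y$ be the current connection and let $\zeta$ be the total amount inserted so far at the source $1$. Note that $h_f(p_g)=b(g)(f)$. By (\ref{inspath}), inserting $Z_J^f$ multiplies $e^{-ij\zeta}y_{p_g}$ on the left by a conjugate of $e^{ihZ_J^f}$, where $h=(b(g)-j\delta_1)(f)$. The conjugating unitary lies in $\mc P$. By (\ref{mart}) and (\ref{gJ}), the total drift is at most $\pi^2\eta^2$ and the total centered norm is at most $\sqrt2\,\pi\eta$.
\end{proof}

\section{Applications}

The main application is Theorem \ref{t1}, from which the statement on random groups, Theorem \ref{t2}, is derived. We need three more lemmas. The first constructs currents for setting (I), and the other two prepare the currents for setting (II). Put
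$$\ell=L-15P,\qquad\theta=Q/\ell^2 .$$

\begin{lema}\label{l4}
i) If $\theta<1$, there is a system of currents in setting (I).
\newline ii) Let $m'\leq m$, and define $\theta'$ like $\theta$, with $Q$ computed from $r_1,\ldots,r_{m'}$ only. Let $\mc F'$ be the set of faces $(\gamma,i)$ with $i\leq m'$. If $N\geq1$ is an integer and $\theta'\leq1+1/N$, then for each $f\in\mc F'$ there is a finitely supported cochain $z$ with $\|dz-\delta_f\|^2_{\ell^2(\mc F')}\leq3/N$.
\end{lema}

\begin{proof}
Fix a face $f$. We construct a rooted tree of \emph{nodes}. Each node $A$ is a line together with segments $I_A\subset S_A$ of that line, where $|I_A|=\ell$. The root is a lift of $\partial f$, with $I_A=S_A$ starting at a lift of the base vertex. The children of a node $A$ are all the other lines $B$ which contain an edge of $I_A$. For such a child put $J_B=B\cap I_A$. Let $C_B$ consist of the $5P$ edges that follow $J_B$ along $B$, and let $I_B$ consist of the next $\ell$ edges. Set $S_B=J_BC_BI_B$. Then $|S_B|\leq L-9P$, and $\widehat T=\bigcup_AS_A$ is a subtree of $\mc T$.

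\emph{The nodes are distinct lines.} The \emph{door} of a node $B$ other than the root consists of the edges of $C_B$ numbered $2P+1,\ldots,3P+1$. Deleting its first edge from $\mc T$ leaves a component $H_B^+$ containing $I_B$. Deleting its last edge leaves a component $H_B\subset H_B^+$ containing $I_B$. Recall that distinct lines share at most $P$ edges. Hence every child of $B$ lies in $H_B$, and the parent $A$ of $B$ misses $H_B^+$. A sibling of $B$ also misses $H_B^+$. Otherwise it would contain the geodesic from the door to $A$, which has more than $P$ edges on $B$.

It follows that $H_{B'}^+\subset H_B$ for each child $B'$ of $B$, and that siblings have disjoint sets $H^+$. By induction, all strict descendants of $B$ lie in $H_B$, while all other nodes except $B$ miss $H_B^+$. So $B$ is the only node containing its door, and no line occurs twice. In particular, a node $B$ contains an edge of $I_A$ only if $A$ is $B$ or the parent of $B$.

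\emph{Every line meets $\widehat T$ in at most $L-6P$ edges.} Let a segment of a line $B$ lie in $\widehat T$, with ends in $S_A$ and $S_{A'}$. It is covered by the segments $S_{A''}$, where $A''$ runs along the path from $A$ to $A'$ in the tree of nodes. If $A''$ is neither an end of this path nor its point nearest to the root, then the segment crosses the door of $A''$, and so $A''=B$. Thus the path has at most four nodes. One of them may be $B$ and contribute at most $L-9P$ edges. Each of the others contributes at most $P$.

By (S1), $\widehat T$ therefore embeds in $\mc G$.

\emph{Distinct nodes project to distinct faces.} Suppose that $B\neq B'$ project to the same face. Take a vertex $v\in S_B$, and let $v'$ be the vertex of $B'$ nearest to $v$. Then $v'\in\widehat T$. Choose $v''\in B'$ within distance $L/2$ of $v'$ and with the same image as $v$. Since boundaries of faces are embedded and $B\neq B'$, we have $v''\neq v$. The geodesic $[v,v']\cup[v',v'']$ shares at most $L/2$ edges with $B'$, and at most $L-5P$ with any other line. This contradicts (S1).

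We now identify $\widehat T$ with its image and the nodes with faces. Any face containing an edge of some $I_A$ lifts to a line through that edge, so it is a node. On the boundary of a node $B$, the edges belonging to $\bigcup_AI_A$ are exactly those of $J_B\cup I_B$.

Define $h_f$ to be $1/\ell$ on each edge of the root segment. Recursively, put $\phi_B=h_f(J_B)$ and let $h_f=-\phi_B/\ell$ on each edge of $I_B$, all edges being oriented along $B$. Let $h_f=0$ on the remaining edges of $\mc G$. Then $h_f(S_B)=0$ for each node other than the root, and $dh_f=\delta_f$. If $A$ is the parent of $B$, then $|\phi_B|=|\phi_A||J_B|/\ell$, with the convention $|\phi_A|=1$ at the root. By (\ref{overlap}),
\begin{equation}\label{energy}
\sum_{B\text{ in generation }k}\phi_B^2\leq\theta^k .
\end{equation}

Let $T_f$ consist of $\widehat T$, the stalk of $f$, and the stalks of those other nodes $B$ whose base vertex is interior to $S_B$. Such a base vertex cuts $S_B$ into successive parts $S'$ and $S''$, and we give the stalk the value $h_f(S')=-h_f(S'')$. Its modulus is at most $|\phi_B|$. All other stalks get the value zero. Conditions (C1) and (C2) now hold. The edges of generation $k$ are within distance $(k+1)L+1$ of $v_f$ in $T_f$. Hence, if $\theta<1$, (\ref{energy}) gives
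$$\sum_eh_f(e)^2(1+|\pi_{f,e}|)^2<\infty .$$
Carry out the construction for the $m$ faces based at $o$, and translate. Then (\ref{kappa}) holds, which proves i).

For ii), admit as nodes only lifts of faces in $\mc F'$. The proofs above are unchanged, and (\ref{energy}) holds with $\theta'$. Obtain $z$ from $h_f$ by multiplying its values on the segments $I_B$ of generation $k$ by $\max(1-k/N,0)$. Then $dz(f)=1$, and $dz(B)=\phi_B/N$ for nodes in generations $1,\ldots,N$. The function $dz$ vanishes elsewhere on $\mc F'$. The squared error is at most $N^{-2}\sum_{k=1}^N(\theta')^k\leq3/N$.
\end{proof}

For a word $w$ in two letters $a,t$, let $\partial_aw$ and $\partial_tw$ be its Fox derivatives. Every cocycle satisfies $b(w)=(\partial_aw)b(a)+(\partial_tw)b(t)$.

\begin{lema}\label{l5}
For all $\epsilon,\lambda>0$ there is a word $w\in\mb F_2=\langle a,t\rangle$ such that, in $\mc L(\mb F_2)$, $\tau\big(1_{[0,\lambda]}(|\partial_aw|)\big)<\epsilon$.
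\end{lema}

\begin{proof}
Fix integers $R,K,N\geq1$ and put $k=R^2K$. Let $g_1,\ldots,g_k$ run through the words $(at^j)^R$, $1\leq j\leq R^2$, each taken $K$ times. Set
$$\gamma_l=t^{Nl}at^{-Nl},\qquad w=\gamma_1g_1\cdots\gamma_kg_k,\qquad V_l=\gamma_1g_1\cdots g_{l-1}\gamma_l .$$
Then $\partial_aw=\sum_lV_l\,\partial_ag_l+E$. Here $E$ is a sum of $k$ group elements with distinct exponent sums in $a$, so $\|E\|_2=\sqrt k$.

As $N\to\infty$, any fixed nontrivial element of $\mb F_2*\mb F_k$ has nontrivial image under the substitution of the $\gamma_l$ for the generators of $\mb F_k$. Indeed, the long powers of $t$ keep the middle letters of the $\gamma_l$ from cancelling. Hence the $V_l$ converge in distribution to free Haar unitaries, free from $\mc L(\mb F_2)$. Next let $K\to\infty$. By the free central limit theorem, $(kR)^{-1/2}\sum_lV_l\,\partial_ag_l$ converges in $*$-distribution to
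$$y=\sum_{j=1}^{R^2}y_j\zeta_j,\qquad\zeta_j=R^{-3/2}\sum_{i=0}^{R-1}(at^j)^i,$$
where the $y_j$ are free circular elements, free from $\mc L(\mb F_2)$.

Put $X=\sum_j\zeta_j^*\zeta_j$. The element $y$ is circular over $\mc L(\mb F_2)$, with covariances $\beta\mapsto\tau(\beta)X$ and $\beta\mapsto\tau(\beta X)$. It therefore has the same $*$-distribution as $y_1X^{1/2}$. The subgroups $\langle at^j\rangle$ meet trivially, so $\|X-1\|_2^2\leq1/R$. Thus $\|y_1X^{1/2}-y_1\|_2\leq R^{-1/2}$. Also $(kR)^{-1/2}\|E\|_2=R^{-1/2}$.

Consequently, if $R$, then $K$, then $N$ are large, the distribution of $(kR)^{-1/2}|\partial_aw|$ is arbitrarily close to that of $|y_1|$. The latter has no atom at zero, and $kR\to\infty$.
\end{proof}

\begin{lema}\label{l6}
Assume that $\theta<1$ and $n-m\geq2$. Let $\Lambda\subset\Gamma$ have finite index, let $F\subset\Lambda$ be finite, and let $\epsilon>0$. There are $w\in\Lambda$ and a real closed cochain $z$ on $\mc G$ such that
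\begin{equation}\label{moment}
\sum_ez(e)^2(1+\dist(o,e_-))^2<\infty
\end{equation}
and the associated cocycle satisfies $\|b(w)-\delta_1\|_2<\epsilon$ and $\|b(g)\|_2<\epsilon$ for all $g\in F$.
\end{lema}

\begin{proof}
We first check that the closed cochains with finite moment (\ref{moment}) are dense in $\mc Z$. Restrict the currents $h_f$ of Lemma \ref{l4} to $\mc G$. For finitely supported $z_0$, the cochain $z_0-\sum_fdz_0(f)h_f$ is closed and has finite moment. Let $\Pi$ be the projection onto the orthogonal complement in $\mc Z$ of all these cochains. It commutes with $\Gamma$. For an edge $e$ put $\psi=\Pi\delta_e$. The function $\chi(f)=\langle\psi,h_f\rangle$ is square summable, because its values are those of the $m$ cochains $\Pi h_{(1,i)}$ on the orbit of $e$, up to conjugation. Orthogonality gives $\psi=d^*\chi$. Since $d\psi=0$, this forces $\psi=0$. So $\Pi=0$.

As we may also take real parts, it is enough to find $w$ and some $b\in\mc Z$ satisfying the two inequalities.

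Choose a generator $t$ on which not all cocycles vanish, and let $\mc Z_t=\{b\in\mc Z:b(t)=0\}$. By (S3), $\mc Z_t$ has codimension exactly one. It is nonzero because $\dim\mc Z\geq2$. Choose a generator $a$ on which not all elements of $\mc Z_t$ vanish. By (S3) again, the map $b\mapsto b(a)$ from $\mc Z_t$ to $\ell^2(\Gamma)$ has dense range. Moreover, $b\mapsto(b(a),b(t))$ has dense range on $\mc Z$.

It follows that $a$ and $t$ generate a free group. Indeed, a shortest relation between them would trace an embedded cycle. One of its Fox derivatives would then be nonzero in $\mb Z\Gamma$, contradicting the density of the range. Replace $a$ and $t$ by positive powers lying in $\Lambda$. They are still free, $\mc Z_t$ can only grow, and $b\mapsto b(a)$ still has dense range on $\mc Z_t$, since $1+u_a+\cdots+u_a^{j-1}$ has dense range.

By polar decomposition there are a projection $p\in\mc L(\Gamma)$ with $\tau(p)>1-\epsilon^2/2$ and a constant $C$ with the following property. Every $\xi\in p\ell^2(\Gamma)$ equals $b(a)$ for some $b\in\mc Z_t$ with $\|b\|\leq C\|\xi\|_2$. Given $\lambda$, Lemma \ref{l5} provides $w\in\langle a,t\rangle$ such that $p'=1_{(\lambda,\infty)}(|\partial_aw|)$ has trace greater than $1-\epsilon^2/2$. The operator $\partial_aw$ is bounded below by $\lambda$ on $(p\wedge p')\ell^2(\Gamma)$. It maps this subspace onto $p''\ell^2(\Gamma)$, for a projection $p''$ with $\tau(p'')>1-\epsilon^2$. We obtain $b\in\mc Z_t$ with $b(w)=p''\delta_1$ and $\|b\|\leq C/\lambda$. For large $\lambda$ this cocycle has the required properties.
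\end{proof}

\begin{teo}\label{t1}
Let $\Gamma=\langle s_1,\ldots,s_n\mid r_1,\ldots,r_m\rangle$, where the relators are cyclically reduced of length $L$. Assume that
$$L\geq30P\qquad\text{and}\qquad Q<(L-15P)^2 .$$
The following statements hold:
\newline i) $\mc L(\Gamma)*\mc L(\mb F_{3m})\simeq\mc L(\mb F_{n+2m})$, and $\mc L(\Lambda)*\mc L(\mb F_\infty)\simeq\mc L(\mb F_\infty)$ for every subgroup $\Lambda\subset\Gamma$;
\newline ii) if $n-m\geq2$, then $\mc L(\Lambda)\simeq\mc L(\mb F_2)$ for every subgroup $\Lambda\subset\Gamma$ of finite index, and in particular for $\Lambda=\Gamma$.
\end{teo}

\begin{proof}
i) Work in setting (I), with the currents of Lemma \ref{l4} and $D^0=\{c_1,c_2\}''$. By (F1), $c_1$ is a product of symmetries in $D^0$. Start from the trivial connection and apply Lemma \ref{l3} once for each symmetry. We obtain a free equivariant connection $x$ whose flux at every face $f$ is the copy of $c_1$ in $D_f$.

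For $w\in\mb F_n$, let $\bar w$ be its image in $\Gamma$ and let $p(w)$ be the path reading $w$ from $o$. By equivariance,
$$X_w=x_{p(w)}u_{\bar w}\in\mc N\rtimes\Gamma$$
is multiplicative in $w$. Let $y_i$ be the value of $x$ on the stalk of $(1,i)$. For $j=1,2,3$ let $c_{ij}$ be the copy of $c_j$ in $y_i^*D_{(1,i)}y_i$. Then $X_{r_i}=c_{i1}$.

Let $\mb F$ be the free group on $s_1,\ldots,s_n$ and $2m$ further letters $a_{i2},a_{i3}$. Extend $X$ to $\mb F$ by $a_{ij}\mapsto c_{ij}$, and extend the quotient map to $\mb F\to\Gamma$ by $a_{ij}\mapsto1$. By (S2), the kernel of this map is generated by the elements
$$t_fr_it_f^{-1},\qquad t_fa_{i2}t_f^{-1},\qquad t_fa_{i3}t_f^{-1},\qquad f=(\gamma,i).$$
Their images under $X$ are the three free generators of $x_{p_f}D_fx_{p_f}^*$. Since $x$ is free, these images are free Haar unitaries generating $\mc N$. So $X$ has trace zero on each nontrivial element of the kernel. An element outside the kernel is sent into some $\mc Nu_\gamma$ with $\gamma\neq1$, and has trace zero as well.

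Therefore $X$ extends to an isomorphism $\mc L(\mb F)\simeq\mc N\rtimes\Gamma$. If $\widetilde\Lambda\subset\mb F$ is the preimage of $\Lambda$, it restricts to
\begin{equation}\label{stable}
\mc L(\widetilde\Lambda)\simeq\mc N\rtimes\Lambda\simeq\mc L(\Lambda)*D^{*m[\Gamma:\Lambda]} .
\end{equation}
The group $\widetilde\Lambda$ is free, so i) follows.

ii) Put $\mc M=\mc L(\Lambda)$. In view of (\ref{stable}) and (F2), it suffices to prove that $\mc M\simeq\mc M*D$. Work in setting (II), where $\mc N\rtimes\Lambda=\mc M*D$.

Fix $l\in\{1,2,3\}$ and choose $D^0$ to contain $c_l$. By (F1), write $c_l=\varsigma_1\cdots\varsigma_k$ with symmetries $\varsigma_j\in D^0$. Given a finite set $F\subset\Lambda$ and $0<\epsilon<1$, take $w$ and $z$ from Lemma \ref{l6}. The translates of $z$ by $\Lambda$, with geodesic paths, form a system of currents by (\ref{moment}).

Apply Lemma \ref{l3} to the trivial connection and the symmetry $\varsigma_j$. The resulting connection $x'$ is free and equivariant. Hence the formulae $u_g\mapsto x'_{p_g}u_g$ and $d\mapsto d$, for $g\in\Lambda$ and $d\in D$, define an automorphism $\alpha_j$ of $\mc M*D$. By Lemma \ref{l3} ii),
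$$\|\alpha_j(u_g)-u_g\|_2\leq20\epsilon\quad(g\in F),\qquad\|\alpha_j(u_w)-\varsigma_ju_w\|_2\leq20\epsilon .$$
Let $\beta$ be the automorphism which sends $c_l$ to $c_lu_w^*$ and fixes $\mc M$ and the other two generators of $D$. Then $\vartheta=\beta\alpha_k\cdots\alpha_1$ also fixes those two generators, and
\begin{equation}\label{capture}
\|\vartheta(u_g)-u_g\|_2\leq20k\epsilon\quad(g\in F),\qquad\|\vartheta(u_w)-c_l\|_2\leq20k\epsilon .
\end{equation}
Note that $k$ does not depend on $F$ or $\epsilon$.

Do this for $l=1,2,3$ in turn, adding the words already chosen to $F$. We obtain automorphisms $\vartheta_l$ and words $w_l$. The product $\vartheta_1\vartheta_2\vartheta_3$ is arbitrarily close to the identity on $F$, and it sends each $u_{w_l}$ arbitrarily close to $c_l$. Approximating by polynomials, we conclude that for every $y\in\mc M*D$ there are automorphisms $\vartheta$ of $\mc M*D$, arbitrarily close to the identity on $\mc M$, for which $\dist_2(y,\vartheta(\mc M))$ is arbitrarily small.

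The embeddings of $\mc M$ into $\mc M*D$ form a complete metric space for pointwise $\|\cdot\|_2$-convergence. Let $\mc E$ be the closure in this space of the restrictions of automorphisms. For $y\in\mc M*D$ and $\epsilon>0$, the set
$$\{\iota\in\mc E:\dist_2(y,\iota(\mc M))<\epsilon\}$$
is open. It is also dense: to approximate $\vartheta_0|_{\mc M}$, apply the preceding paragraph to $\vartheta_0^{-1}(y)$ and compose with $\vartheta_0$. By the Baire theorem, some $\iota\in\mc E$ has dense range. It is an isomorphism of $\mc M$ onto $\mc M*D$.
\end{proof}

The hypothesis is easy to check in examples. It holds, for instance, if $P=1$, $L\geq30$, and each generator occurs with either sign at most $L/4$ times in the whole list of relators. For random relators it holds up to the exact threshold.

\begin{teo}\label{t2}
Fix $n\geq2$ and $m\geq1$. Let $r_1,\ldots,r_m$ be independent, uniformly distributed cyclically reduced words of length $L$, and let $\Gamma=\langle s_1,\ldots,s_n\mid r_1,\ldots,r_m\rangle$. With probability tending to one as $L\to\infty$, the following statements hold:
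\newline i) if $m\leq n-2$, then $\mc L(\Lambda)\simeq\mc L(\mb F_2)$ for $\Lambda=\Gamma$ and for every subgroup $\Lambda\subset\Gamma$ of finite index;
\newline ii) if $m\geq n-1$, then $\mc L(\Gamma)$ is strongly $1$-bounded, and so is not a free group factor.
\end{teo}

\begin{proof}
A uniform cyclically reduced word is a uniform reduced word conditioned on an event of probability at least $2/3$. Its law is invariant under rotation. Fix $k\leq L/4$ and two distinct positions, and rotate so that neither window of length $k$ wraps around. Overlapping windows in $r_i$ and $r_i^{-1}$ cannot carry the same word. In all other cases, agreement prescribes each letter of the later window in terms of earlier letters. Therefore
\begin{equation}\label{tail}
\mb EM_k(i)\leq CL^2(2n-1)^{-k}\qquad(k\leq L/4),
\end{equation}
where $C$ depends only on $m$. In particular, $P\leq3\log L$ with probability tending to one.

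For fixed $k$, the law of large numbers for the Markov chain of reduced words shows that each reduced word of length $k$ has limiting frequency $(2n)^{-1}(2n-1)^{1-k}$ in each relator. Hence
$$L^{-2}M_k(i)\longrightarrow\frac mn\,(2n-1)^{1-k}$$
in probability. The tail of the sum (\ref{Q}) is controlled by (\ref{tail}) and the bound on $P$. We obtain, in probability,
\begin{equation}\label{limit}
\theta\longrightarrow\frac mn\Big(1+2\sum_{k\geq2}(2n-1)^{1-k}\Big)=\frac m{n-1}.
\end{equation}
If $m\leq n-2$ the limit is less than one, and Theorem \ref{t1} gives i).

If $m\geq n-1$, apply Lemma \ref{l4} ii) with $m'=n-1$ and $N=3n$. By (\ref{limit}), $\theta'\to1$, so its hypothesis holds with probability tending to one. Let $d'$ be the coboundary with values in $\ell^2(\mc F')$. Then
$$\dim\overline{\operatorname{im}d'}=\sum_{i=1}^{n-1}\Big(1-\dist\big(\delta_{(1,i)},\operatorname{im}d'\big)^2\Big)\geq(n-1)\Big(1-\frac1n\Big)>n-2 .$$
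Thus $1+\beta_1^{(2)}(\Gamma)=\dim\mc Z<2$. By (S3) this dimension is an integer, so $\beta_1^{(2)}(\Gamma)=0$. The group is residually finite, hence sofic, and (F3) gives ii).
\end{proof}

\begin{coro}
The proportion of cyclically reduced words $r$ of length $L$ for which $\mc L(\langle s_1,\ldots,s_n\mid r\rangle)\simeq\mc L(\mb F_2)$ tends to $1$ as $L\to\infty$ if $n\geq3$, and to $0$ if $n=2$.
\end{coro}

\begin{proof}
Take $m=1$ in Theorem \ref{t2}.
\end{proof}

\end{document}
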